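\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\spn}{span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

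\title{Correctors and differentiability of the surface tension for random minimal cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider minimal cuts in $\Z^d$, $d\ge4$, with independent capacities bounded away from zero and infinity. These are the ground-state interfaces of the random-bond Ising ferromagnet. We prove that the surface tension, or flow constant, is differentiable at every vector with rationally independent coordinates. More precisely, the face of the Wulff crystal with normal $\theta$ is parallel to the span of the integer vectors orthogonal to $\theta$. Theorems of this type were known for periodic media. We also show that every point of non-differentiability carries a stationary corrector, and hence localized interfaces and non-constant ground states. Nothing is assumed about the strength of the disorder, the regularity of its law, or the curvature of the crystal. The corrector is built by repeatedly sorting conditionally independent copies of an approximate one.
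\end{abstract}

\tableofcontents

\section{Introduction}

Minimal cuts in a lattice with random capacities were studied by Kesten \cite{Kesten} as the codimension-one counterpart of first-passage percolation. They are also the zero-temperature domain walls of the disordered Ising ferromagnet. Their energy per unit area determines the equilibrium shape of a droplet; see \cite{RT,Wouts} for limit theorems and \cite{BGP} for the physical background.

We write $(x,i)$ for the edge of $\Z^d$ from $x$ to $x+\ev_i$, and $J_i(x)$ for its capacity. Let $Q_N=[-N,N]^d\cap\Z^d$, and let $E_N$ be the set of edges with an endpoint in $Q_N$. For $\theta\in\R^d\setminus\{0\}$, let $\cA_N$ be the family of sets $A\subseteq\Z^d$ that agree with $\{x:\theta\cdot x>0\}$ outside $Q_N$. Put
\[
\Per_N(A)=\sum_{(x,i)\in E_N}J_i(x)\,|\one_A(x+\ev_i)-\one_A(x)|,\qquad \cut_N(\theta)=\min_{A\in\cA_N}\Per_N(A).
\]
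Let $s_N$ be the $(d-1)$-dimensional area of $\theta^\perp\cap[-N,N]^d$, divided by $|\theta|$. The \emph{surface tension} is
\begin{equation}\label{eq:sigma}
\sigma(\theta)=\lim_{N\to\infty}\frac{\E\cut_N(\theta)}{s_N},\qquad \sigma(0)=0 .
\end{equation}
It is convex and positively homogeneous.

Our subject is the problem of where $\sigma$ is differentiable. For periodic media the answer belongs to Aubry--Mather theory: corners occur only at vectors that satisfy an integer relation, and only in the directions of those relations. This was proved in various settings by Mather \cite{Mather}, Senn \cite{Senn}, Auer--Bangert \cite{AB} and Chambolle--Goldman--Novaga \cite{CGN}. The proofs use minimizers that stay a bounded distance from a hyperplane and do not cross their own lattice translates; see also \cite{CL}. In a random medium a translate of a minimizer is not a minimizer, and infinite minimizers need not exist. Ergodicity alone is not enough either. In the plane, every centrally symmetric convex body is the limit shape of some ergodic model \cite{HM}.

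For independent weights there has been recent progress in the plane, where cuts are paths. Differentiability at the edge of the percolation cone is due to Auffinger--Damron \cite{AD}. Differentiability in all directions has now been obtained for first-passage percolation with Gamma weights \cite{OAI} and for the corner growth model \cite{JRS}. For path models in the continuum it follows from invariance under shears \cite{BD}. The situation for $d\ge4$ is different. There Bassan--Gilboa--Peled \cite{BGP} proved that horizontal interfaces stay localized under weak disorder, so corners are expected to survive, and the task is to locate them. As far as we know, for $d\ge 4$ and a general capacity law nothing has been proved about this beyond what holds for every convex function.

We show that the periodic restriction on corners holds for independent capacities when $d\ge4$, however strong the disorder. The main step is to show that a corner by itself produces the infinite minimizers that are otherwise unavailable.

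\subsection{Main results}

We make the following assumption.
\begin{enumerate}
\item[{\bf A}] The dimension is $d\ge4$. The capacities are independent and take values in $[1,b]$ for some $b<\infty$. The law of $J_i(x)$ does not depend on $x$.
\end{enumerate}
The lower bound $1$ is a normalization. Atoms are allowed, and the law may depend on $i$.

The \emph{Wulff crystal} and its face with normal $\theta$ are
\[
W=\{w\in\R^d: w\cdot\xi\le\sigma(\xi)\text{ for all }\xi\},\qquad W_\theta=\{w\in W:w\cdot\theta=\sigma(\theta)\}.
\]
The set $W_\theta$ is the subdifferential of $\sigma$ at $\theta$. Thus $\sigma$ is differentiable at $\theta$ exactly when $W_\theta$ is a single point.

\subsubsection{Differentiability}

Let $\cL_\theta=\{z\in\Z^d:\theta\cdot z=0\}$.

\begin{thm}\label{thm:rational}
Assume {\bf A} and let $\theta\ne0$. If $w,w'\in W_\theta$, then $w-w'\in\spn\cL_\theta$.
\end{thm}

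\begin{cor}\label{cor:diff}
Assume {\bf A}.
\begin{enumerate}
\item The surface tension is differentiable at every $\theta$ whose coordinates are linearly independent over $\mathbb{Q}$.
\item Every $(d-1)$-dimensional face of $W$ has an integer normal vector.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case $\cL_\theta=\{0\}$, so $W_\theta$ is a point. In the second, $\cL_\theta$ has rank $d-1$, so its orthogonal complement is a rational line.
\end{proof}

\begin{rem}
Some exceptional directions must be allowed: for $J\equiv1$ the crystal is a cube. We do not decide which vectors with $\cL_\theta\ne\{0\}$ are corners for a given law.
\end{rem}

\subsubsection{Localized interfaces}

A set $A\subseteq\Z^d$ is a \emph{ground state} if changing it at finitely many vertices never lowers the total capacity of its edge boundary. It is \emph{non-constant} if it is neither $\varnothing$ nor $\Z^d$. Let $T_z$ be the shift $(T_zJ)_i(x)=J_i(x+z)$.

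\begin{thm}\label{thm:corrector}
Assume {\bf A} and suppose that $\sigma$ is not differentiable at $\theta\ne0$. There is a real measurable function $\varphi$ of $J$ such that $u(x)=\theta\cdot x+\varphi(T_xJ)$ has the following properties.
\begin{enumerate}
\item $\E\sum_iJ_i(0)\,|u(\ev_i)-u(0)|=\sigma(\theta)$.
\item Almost surely, $A_t=\{u>t\}$ is a non-constant ground state for every $t\in\R$.
\item (Localization.) As $h\to\infty$,
\[
\sup_{x,t:\ |\theta\cdot x-t|\ge h}\P\big(\one_{A_t}(x)\ne\one\{\theta\cdot x>t\}\big)\to0 .
\]
\end{enumerate}
\end{thm}

We call $\varphi$ a \emph{corrector}. Non-constant ground states were constructed in \cite{BGP} for sufficiently concentrated laws. Theorem~\ref{thm:corrector} gives the following alternative at any strength of disorder.

\begin{cor}
Assume {\bf A}. Then $\sigma$ is continuously differentiable on $\R^d\setminus\{0\}$, or non-constant ground states exist almost surely.
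\end{cor}

\begin{proof}
A convex function that is differentiable on an open set is continuously differentiable there. If $\sigma$ is not differentiable on $\R^d\setminus\{0\}$, apply Theorem~\ref{thm:corrector}.
\end{proof}

\begin{rem}
The condition $d\ge4$ is used only in Section~\ref{sec:iteration}, through the inequality $2/(d+1)<1/2$. We make no claim for $d=2,3$.
\end{rem}

\subsection{Notation}

For $u:\Z^d\to\R$ let $\nabla_iu(x)=u(x+\ev_i)-u(x)$. A \emph{flow} is a real function $g=(g_i(x))$ on the edges, and
\[
\dv g(x)=\sum_i\big(g_i(x)-g_i(x-\ev_i)\big).
\]
We drop the arguments in statements about a single edge. A flow $g$ \emph{calibrates} $u$ if on every edge
\[
|g|\le J\qquad\text{and}\qquad g\,\nabla u=J\,|\nabla u| .
\]
The second condition says that $g=J\sgn\nabla u$ wherever $\nabla u\ne0$.

A collection of random fields is \emph{stationary} if its joint law with $J$ is invariant under $\Z^d$. It is \emph{transversely stationary} if this holds for the subgroup $\{0\}\times\Z^{d-1}$. A \emph{factor} is a field of the form $X(x)=X_0(T_xJ)$. Functions called $u$ always have the form $u(x)=\theta\cdot x+\varphi(x)$, and stationarity refers to $\varphi$.

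The \emph{abscissa} of an edge is the first coordinate of its midpoint. Edges $(x,i)$ with $i\ge2$ are \emph{transverse}. For $y\in\Z$ we write $X[y]$ for $X(y\ev_1)$.

The constants $c$, $C$, and those implicit in $O(\cdot)$, may depend on $d$, $b$, $\theta$ and the vectors $w^\pm$ fixed in Section~\ref{sec:systems}. They depend on nothing else. Assumption {\bf A} is in force from now on.

\subsection{Structure of the paper}

Section~\ref{sec:flows} represents points of $W$ by stationary flows and records an identity for comparing two calibrated functions. Section~\ref{sec:approx} gives approximate correctors with a power rate. In Section~\ref{sec:systems} we show that, at a corner, an approximate corrector is nearly independent of the capacities in a slab, and we introduce the sorting operation. Section~\ref{sec:construction} iterates this operation to obtain an exact corrector. Section~\ref{sec:rational} studies the flux through its level sets, and Section~\ref{sec:proofs} deduces the main theorems. A counting lemma is proved in Appendix~\ref{sec:appendix}.

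\section{Flows and calibrations}\label{sec:flows}

This section collects the convex duality that we need. Its periodic version is in \cite{CGN}.

\subsection{The variational formula}

For a stationary $\varphi$ define
\[
\cE_\theta(\varphi)=\E\sum_iJ_i(0)\,|\theta_i+\nabla_i\varphi(0)| .
\]
We turn a finite cut into a stationary function by averaging over its position. Averaging over the boundary condition, followed by a weak limit on an enlarged space, is the method by which Damron--Hanson \cite{DH} construct stationary Busemann functions. We use the averaging here and the weak limit in Section~\ref{sec:limit}.

\begin{lem}\label{lem:average}
There are vectors $\theta_N\to\theta$ with the following property. Let $A(J)\in\cA_N$ be a random set that agrees with a deterministic $A_0\in\cA_N$ outside a deterministic set of $V$ vertices. Then there is a factor $\varphi$ with $|\varphi|\le V/s_N$ and $\cE_{\theta_N}(\varphi)\le\E\Per_N(A)/s_N$.
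\end{lem}

\begin{proof}
Put $\theta_{N,i}=s_N^{-1}\sum_{z:(z,i)\in E_N}\nabla_i\one_{A_0}(z)$. The sum telescopes, so it does not depend on $A_0$. The divergence theorem on $[-1,1]^d\cap\{\theta\cdot x>0\}$ gives $\theta_N\to\theta$. Define
\[
\varphi(x)=\frac1{s_N}\sum_{y\in\Z^d}\big(\one_{A(T_yJ)}-\one_{A_0}\big)(x-y).
\]
This is a factor bounded by $V/s_N$, and
\[
\theta_{N,i}+\nabla_i\varphi(0)=\frac1{s_N}\sum_{z:(z,i)\in E_N}\nabla_i\one_{A(T_{-z}J)}(z).
\]
Multiply by $J_i(0)=(T_{-z}J)_i(z)$, use the triangle inequality and take expectations.
\end{proof}

Let $\mathfrak F$ be the set of factor flows $f$ with $|f|\le J$ and $\dv f=0$. We write $\E f$ for the vector $(\E f_i(0))_{i}$.

\begin{prop}\label{prop:duality}
The limit \eqref{eq:sigma} exists and equals the infimum of $\cE_\theta(\varphi)$ over bounded factors $\varphi$. Moreover $W=\{\E f:f\in\mathfrak F\}$.
\end{prop}

\begin{proof}
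Apply Lemma~\ref{lem:average} to a minimizer, chosen by a fixed rule. Since $|\cE_\theta-\cE_{\theta_N}|\le C|\theta-\theta_N|$, the infimum is at most $\liminf_N\E\cut_N(\theta)/s_N$.

Conversely, fix a bounded factor $\varphi$ and let $u=\theta\cdot x+\varphi$. For $0\le t\le\sqrt N$, use as a competitor the member of $\cA_N$ that equals $\{u>t\}$ on $Q_N$. The change outside $Q_N$ affects $o(s_N)$ edges of $E_N$, uniformly in $t$. Only edges $(x,i)$ with $\theta\cdot x$ within a bounded distance of $[0,\sqrt N]$ can be cut by these sets. For each $i$ there are at most $(1+o(1))\sqrt N s_N$ such edges in $E_N$. Averaging over $t$ and using $\int|\nabla\one\{u>t\}|\,\md t=|\nabla u|$, we get
\[
\limsup_N\E\cut_N(\theta)/s_N\le\cE_\theta(\varphi).
\]

Next, $\cE_\theta(\varphi)$ is the maximum of $\E\sum_if_i(0)(\theta_i+\nabla_i\varphi(0))$ over factor flows with $|f|\le J$. These flows form a convex, weakly compact subset of $L^2$. By the minimax theorem we may exchange this maximum with the infimum over $\varphi$. For fixed $f$ the infimum is $\theta\cdot\E f$ if $\dv f=0$, and $-\infty$ otherwise. So $\sigma$ is the support function of the compact convex set $\{\E f:f\in\mathfrak F\}$, which is therefore $W$.
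\end{proof}

The next lemma does not require $\varphi$ to be integrable, or to be a factor.

\begin{lem}\label{lem:exact}
Let $(\varphi,g)$ be stationary, with $\varphi$ real-valued and $\dv g=0$. Suppose that $g$ calibrates $u=\theta\cdot x+\varphi$. Then $\cE_\theta(\varphi)=\sigma(\theta)$, and each $f\in\mathfrak F$ with $\E f\in W_\theta$ almost surely calibrates $u$.
\end{lem}

\begin{proof}
Let $\varphi^N$ be $\varphi$ truncated at $\pm N$. On each edge $\nabla\varphi^N=\lambda^N\nabla\varphi$, where $\lambda^N\in[0,1]$ and $\lambda^N\to1$. If $h$ is a bounded stationary flow with $\dv h=0$, then $\E\sum_ih_i(0)\nabla_i\varphi^N(0)=0$. For $h=g$ this reads
\[
\E\sum_i\lambda_i^NJ_i|\nabla_iu|=\E\sum_i\lambda_i^Ng_i\theta_i .
\]
By Fatou's lemma $\nabla u$ is integrable. Dominated convergence now gives $\E\sum_ih_i\nabla_iu=\theta\cdot\E h$ for every such $h$. Since $\E[g\mid J]\in\mathfrak F$,
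\[
\E\sum_iJ_i|\nabla_iu|=\theta\cdot\E g\le\sigma(\theta)=\E\sum_if_i\nabla_iu .
\]
But $J|\nabla u|\ge f\nabla u$ on every edge, so equality holds throughout.
\end{proof}

\subsection{Comparing two calibrated functions}

For a transversely stationary function $X$ on edges and integers $p\le q$, set
\[
\langle X\rangle_{p,q}=\sum_{y=p}^{q-1}\E X_1[y]+\sum_{y=p}^q\sum_{i\ge2}\E X_i[y].
\]
This is the expected sum of $X$, per unit transverse area, over edges with abscissa in $[p,q]$. Let $h$ be a bounded flow and $\chi$ a bounded function on vertices, jointly transversely stationary. Summation by parts gives
\begin{equation}\label{eq:parts}
\langle h\nabla\chi\rangle_{p,q}=\E\big(h_1[q]\chi[q]\big)-\E\big(h_1[p-1]\chi[p]\big)-\sum_{y=p}^q\E\big(\chi[y]\dv h[y]\big).
\end{equation}
We will use this when the summands on the left have a sign.

\begin{lem}\label{lem:sign}
On some edge, suppose that $g^+$ and $g^-$ calibrate $u$, and that $\tilde g^+$ and $\tilde g^-$ calibrate $\tilde u$, all for the same capacity. Let $F$ be nondecreasing and $\chi=F(u-\tilde u)$. Then on that edge
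\begin{equation}\label{eq:sign}
(g^\pm-\tilde g^\pm)\nabla\chi\ge0
\end{equation}
and
\begin{equation}\label{eq:tangent}
|(g^+-g^-)\nabla\chi|\le\sum_\pm(g^\pm-\tilde g^\pm)\nabla\chi .
\end{equation}
\end{lem}

\begin{proof}
We have
\[
(g^\pm-\tilde g^\pm)\nabla(u-\tilde u)=J|\nabla u|+J|\nabla\tilde u|-g^\pm\nabla\tilde u-\tilde g^\pm\nabla u\ge0 .
\]
Also $\nabla\chi$ vanishes or has the sign of $\nabla(u-\tilde u)$. This proves \eqref{eq:sign}. If $\nabla\chi\ne0$, then $\nabla u\ne0$ or $\nabla\tilde u\ne0$. In the first case $g^+=g^-$. In the second $\tilde g^+=\tilde g^-$, so $|g^+-g^-|\le\sum_\pm|g^\pm-\tilde g^\pm|$.
\end{proof}

\section{Approximate correctors}\label{sec:approx}

Here we bound the cost of restricting the variational formula to functions of size $M$. The argument combines coarse graining with concentration, in the manner of \cite{FFS,BGP}. The coarse graining is deterministic and is proved in Appendix~\ref{sec:appendix}.

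\begin{lem}\label{lem:classes}
Let $M\ge1$ be an integer. For all large $N$ there are at most $\exp(Cs_NM^{1-d})$ nonempty deterministic classes $\Gamma\subseteq\cA_N$ such that:
\begin{enumerate}
\item for every $J$, every minimizer of $\Per_N$ belongs to some class;
\item every member of a class has at most $Cs_N$ boundary edges in $E_N$;
\item the members of any one class agree outside a set of at most $CMs_N$ vertices.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:rate}
For every integer $M\ge1$ there is a factor $\varphi$ with
\[
|\varphi|\le CM\qquad\text{and}\qquad\cE_\theta(\varphi)\le\sigma(\theta)+CM^{-(d-1)/2}.
\]
\end{prop}

\begin{proof}
We use Talagrand's inequality \cite{Talagrand}: if $G$ is a concave function of independent variables in $[1,b]$, and $G$ is $L$-Lipschitz for the Euclidean norm, then
\[
\P(|G-\E G|>t)\le Ce^{-ct^2/L^2}.
\]
The function $G_\Gamma=\min_{A\in\Gamma}\Per_N(A)$ is concave in $J$. It is $C\sqrt{s_N}$-Lipschitz by item~2 of Lemma~\ref{lem:classes}. A union bound over the classes gives
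\[
\E\max_\Gamma(\E G_\Gamma-G_\Gamma)\le Cs_NM^{-(d-1)/2}.
\]
By item~1, $\cut_N(\theta)=\min_\Gamma G_\Gamma$. Hence some deterministic class satisfies
\[
\E G_\Gamma\le\E\cut_N(\theta)+Cs_NM^{-(d-1)/2}.
\]
Apply Lemma~\ref{lem:average} to an optimal member of this class, using item~3, and take $N$ large.
\end{proof}

\section{Calibrated systems}\label{sec:systems}

In this section and the next, $\sigma$ is not differentiable at $\theta$. Fix distinct $w^+,w^-\in W_\theta$ and flows $f^\pm\in\mathfrak F$ with $\E f^\pm=w^\pm$. After relabelling the coordinates,
\[
a:=w_1^+-w_1^-\ne0 .
\]

Let $\delta>0$ be a parameter, to be fixed in Section~\ref{sec:construction}. Let $\hat f_1^\pm(x)$ be the conditional expectation of $f_1^\pm(x)$ given the capacities with abscissa in $[x_1-r,x_1+r]$. By martingale convergence we can choose an integer $r$ such that
\begin{equation}\label{eq:r}
\sum_\pm\E|f_1^\pm(0)-\hat f_1^\pm(0)|\le\delta .
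\end{equation}
Let $\mathsf M_K$ denote averaging over translations by $\{0\}\times\{0,\dots,K-1\}^{d-1}$. Transverse translations act ergodically on $J$, so we can then choose $K$ such that
\begin{equation}\label{eq:K}
\sum_\pm\E|\mathsf M_K\hat f_1^\pm(0)-w_1^\pm|\le\delta .
\end{equation}

\subsection{Definition and the initial system}

We will keep calibration exact and put the error into the divergence. An error of this kind does not depend on the size of the jumps of $u$.

\begin{df}
A \emph{system} $\cS$ is the law of a stationary collection $(J,\varphi,g^+,g^-)$ in which $J$ has its given law, $\varphi$ is bounded, and both $g^+$ and $g^-$ calibrate $u=\theta\cdot x+\varphi$. We set
\[
Y(\cS)=\sum_\pm\E|\dv g^\pm(0)|,\quad D(\cS)=\sum_\pm\E|g_1^\pm(0)-\hat f_1^\pm(0)|,\quad Z(\cS)=\sum_{i\ge2}\E|\nabla_iu(0)| .
\]
\end{df}

The fields of a system need not be factors.

\begin{lem}\label{lem:initial}
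There is a constant $C_0$, independent of $\delta$, such that for every integer $M\ge1$ some system satisfies
\[
|\varphi|\le C_0M,\qquad Y\le C_0M^{-(d+1)/2},\qquad D\le\delta+C_0M^{-(d+1)/2},\qquad Z\le C_0 .
\]
\end{lem}

\begin{proof}
Let $\varphi^0$ be given by Proposition~\ref{prop:rate}, and let $u^0=\theta\cdot x+\varphi^0$. Take $s$ uniform on $[0,M]$ and independent of $J$. Let $u(x)$ be the largest element of $s+M\Z$ that does not exceed $u^0(x)$. Then $\varphi=u-\theta\cdot x$ is stationary and $|\varphi|\le CM$.

On each edge, $\nabla u$ vanishes or has the sign of $\nabla u^0$, and
\[
\E\big[|\nabla u|\,\big|\,J\big]=|\nabla u^0|,\qquad\P(\nabla u\ne0\mid J)\le|\nabla u^0|/M .
\]
Since $J\ge1$, the first relation bounds $Z$. Let $g^\pm=J\sgn\nabla u$ where $\nabla u\ne0$, and let $g^\pm=f^\pm$ elsewhere. Both flows calibrate $u$, and
\[
\sum_i\E|g_i^\pm-f_i^\pm|\le\frac1M\,\E\sum_i\big(J_i|\nabla_iu^0|-f_i^\pm\nabla_iu^0\big)=\frac{\cE_\theta(\varphi^0)-\sigma(\theta)}M\le CM^{-(d+1)/2}.
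\]
The bounds on $Y$ and $D$ follow from $\dv f^\pm=0$ and \eqref{eq:r}.
\end{proof}

\subsection{Near independence from a slab}

The next proposition is the only place in the construction where $a\ne0$ is used. It says that, at a coarse resolution, the capacities in a slab around the origin carry little information about $\varphi(0)$.

For a $\sigma$-field $\cG$ write
\begin{equation}\label{eq:Delta}
\Delta(t)=\P(\varphi(0)>t\mid\cG)-\P(\varphi(0)>t).
\end{equation}

\begin{prop}\label{prop:slab}
Let $\cS$ be a system, $L\ge1$ an integer and $\ell>0$. If $\cG$ is generated by capacities with abscissas in $(-L,L)$, then
\[
\E\int_\R\big(\Delta(t)-\Delta(t+\ell)\big)^2\,\md t\le C\Theta,\qquad\text{where }\Theta=\ell\,(LY+D+\delta)+KZ .
\]
\end{prop}

\begin{proof}
Let $\cF_y^-$ and $\cF_y^+$ be generated by the capacities with abscissa less than $y$ and greater than $y$, respectively. Take a second copy $(\tilde J,\tilde\varphi,\tilde g^\pm)$ of the system, conditionally independent of the first given $\cF_L^-$. The pair is transversely stationary, and the two sets of capacities agree at abscissas less than $L$. Put $\psi=u-\tilde u$.

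\smallskip\noindent\emph{Step 1: replacing a flow by its mean.}
Let $F$ be $1$-Lipschitz with $|F|\le\ell$. We claim that for all $y,y'$,
\begin{equation}\label{eq:mean}
\E\big((g_1^\pm[y']-w_1^\pm)F(\psi[y])\big)=O(\Theta),
\end{equation}
and likewise for $\tilde g^\pm$. Translate both factors by $z\in\{0\}\times\{0,\dots,K-1\}^{d-1}$ and average over $z$. We have $\E|\psi(y\ev_1+z)-\psi(y\ev_1)|\le2KZ$, so undoing the translation in the second factor costs $O(KZ)$. What remains is at most $\ell\,\E|\mathsf M_Kg_1^\pm(0)-w_1^\pm|$ in absolute value. By \eqref{eq:K} this is at most $\ell(D+\delta)$.

\smallskip\noindent\emph{Step 2: the disagreement is conserved.}
Let $\chi$ be $\psi$ truncated at $\pm\ell$, and let $\rho=|\chi|$. Apply \eqref{eq:parts} on $[0,L]$ with $h=g^\pm-\tilde g^\pm$. By \eqref{eq:mean} and the definition of $Y$,
\[
\langle(g^\pm-\tilde g^\pm)\nabla\chi\rangle_{0,L}=O(\Theta).
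\]
Lemma~\ref{lem:sign} applies to all edges in this sum except the transverse edges of abscissa $L$. On those edges the expected sum of $|\nabla\chi|$ is at most $2Z$. Put $v=g^+-g^-$. Since $|\nabla\rho|\le|\nabla\chi|$, inequality \eqref{eq:tangent} gives $\langle|v\nabla\rho|\rangle_{0,L}=O(\Theta)$.

Now apply \eqref{eq:parts} to $v$ and $\rho$, and use \eqref{eq:mean} in the two boundary terms. The result is
\begin{equation}\label{eq:conserved}
a\,\big(\E\rho[L]-\E\rho[0]\big)=O(\Theta).
\end{equation}

\smallskip\noindent\emph{Step 3: the two halves.}
Let $\Phi$ be the random element $t\mapsto\one\{t<\varphi(0)\le t+\ell\}$ of $L^2(\R)$, and write $\|\cdot\|$ for the norm of $L^2(\P\otimes\md t)$. Two intervals of length $\ell$ that differ by a translation $s$ have a symmetric difference of measure $2\min(|s|,\ell)$. Hence, using stationarity for the second identity,
\[
\E\rho[0]=\|\Phi-\E[\Phi\mid\cF_L^-]\|^2,\qquad\E\rho[L]=\|\Phi-\E[\Phi\mid\cF_0^-]\|^2 .
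\]
So \eqref{eq:conserved} says that
\[
\|\E[\Phi\mid\cF_L^-]-\E[\Phi\mid\cF_0^-]\|^2\le C\Theta .
\]
The same argument on $[-L,0]$, with copies that share $\cF_{-L}^+$, gives
\[
\|\E[\Phi\mid\cF_{-L}^+]-\E[\Phi\mid\cF_0^+]\|^2\le C\Theta .
\]

Let $\Phi^*$, $\Phi^-$ and $\Phi^+$ be the conditional expectations of $\Phi$ given the capacities with abscissas in $(-L,L)$, $(-L,0)$ and $(0,L)$. Project the last two estimates onto the first of these $\sigma$-fields. By independence of the capacities, we obtain $\|\Phi^*-\Phi^\pm\|^2\le C\Theta$.

Now $\Phi^-$ and $\Phi^+$ are independent and both have mean $\E\Phi$. Therefore $\|\Phi^--\E\Phi\|\le\|\Phi^--\Phi^+\|$, and so $\|\Phi^*-\E\Phi\|^2\le C\Theta$. To finish, project onto $\cG$ and note that $\E[\Phi\mid\cG]-\E\Phi$ is the function $t\mapsto\Delta(t)-\Delta(t+\ell)$.
\end{proof}

\subsection{Sorting}\label{sec:sorting}

Fix a system $\cS$ and integers $m\ge2$ and $R>r$. We construct $m$ new systems $\cS_1,\dots,\cS_m$.

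Divide $\Z$ into intervals of $R$ consecutive integers, with a uniform offset independent of $J$. Each interval $[p,q]$ defines a \emph{block} $\{x:p\le x_1\le q\}$. For each block, sample $m$ copies $(\varphi^j,g^{j,\pm})$ from the conditional law of $(\varphi,g^\pm)$ given the capacities with abscissa in $[p-r-1,q+r+1]$. All these samples are taken independently, given $J$ and the offset. Write $u^j=\theta\cdot x+\varphi^j$.

At each vertex $x$, order the copies belonging to its block by increasing value of $u^j(x)$, breaking ties by the index $j$. Let $\pi_x(k)$ be the copy of rank $k$, and put $U^k(x)=u^{\pi_x(k)}(x)$. On the edge $(x,i)$ define
\[
G^{k,\pm}=\begin{cases}J\sgn\nabla U^k&\text{if }\nabla U^k\ne0,\\ g^{\pi_x(k),\pm}&\text{otherwise.}\end{cases}
\]
Both flows calibrate $U^k$. We let $\cS_k$ be the law of $(J,\,U^k-\theta\cdot x,\,G^{k,+},G^{k,-})$. It is stationary because the offset is uniform.

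Two copies \emph{cross} on an edge inside a block if their order differs at its two endpoints. For a fixed sign $\pm$, which we suppress, put on each such edge
\[
\kappa_j=\sum_{l\,:\,l\text{ crosses }j}|g^j-g^l| .
\]

\begin{lem}\label{lem:cross}
On an edge from $x$ to $y=x+\ev_i$ inside a block, for every $k$,
\[
|G^k-g^{\pi_x(k)}|\le\kappa_{\pi_x(k)}\qquad\text{and}\qquad|g^{\pi_x(k)}-g^{\pi_y(k)}|\le\kappa_{\pi_x(k)}+\kappa_{\pi_y(k)} .
\]
\end{lem}

\begin{proof}
Let $j=\pi_x(k)$. The first inequality is trivial if $\nabla U^k=0$. Suppose $\nabla U^k>0$; the other sign is symmetric. If $\nabla u^j>0$, then $g^j=J=G^k$, so assume $\nabla u^j\le0$. At most $k-1$ copies have a value less than $U^k(y)$ at $y$. So some copy $l$ of rank at most $k$ at $x$ satisfies
\[
u^l(y)\ge U^k(y)>U^k(x)\ge\max\{u^l(x),u^j(y)\}.
\]
Then $g^l=J=G^k$, and $l$ crosses $j$.

For the second inequality let $j'=\pi_y(k)$. There is nothing to prove if $j=j'$ or if they cross. Otherwise, by symmetry, suppose that $j$ precedes $j'$ at both endpoints. The $k-1$ predecessors of $j$ at $x$ include neither $j$ nor $j'$. The $k-1$ predecessors of $j'$ at $y$ include $j$. Hence some $l$ precedes $j$ at $x$ and follows $j'$ at $y$. This copy crosses both $j$ and $j'$, and the triangle inequality finishes the proof.
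\end{proof}

\begin{prop}\label{prop:sort}
Let $Y,D,Z$ be the parameters of $\cS$, and let $\bar Y,\bar D,\bar Z$ be the averages of those of $\cS_1,\dots,\cS_m$. Then
\[
\bar Y\le(1+12m)Y+\frac{24mD+8b}R,\qquad\bar D\le D+2mY+\frac{4mD+4b}R,\qquad\bar Z\le Z .
\]
\end{prop}

\begin{proof}
Sorting is a contraction of $\R^m$ in the $\ell^1$ norm, and every transverse edge lies inside a block. This gives $\bar Z\le Z$.

Fix the offset, a block $[p,q]$, and two of its copies $j$ and $l$. Let $\chi(x)$ be the indicator that $j$ follows $l$ at $x$. It is a nondecreasing function of $u^j-u^l$. By \eqref{eq:sign},
\[
(g^j-g^l)\nabla\chi=|g^j-g^l|\,\one\{j\text{ and }l\text{ cross}\}.
\]
We apply \eqref{eq:parts}. The variables $\hat f_1^\pm[q]$ and $\hat f_1^\pm[p-1]$ depend only on capacities shared by the copies. So each of the two boundary terms, summed over both signs, is at most $2D$. The divergence terms total at most $2RY$. Summing over pairs of copies, we get
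\begin{equation}\label{eq:crossbound}
\frac1{mR}\sum_\pm\sum_{j=1}^m\langle\kappa_j^\pm\rangle_{p,q}\le m\Big(\frac{4D}R+2Y\Big).
\end{equation}

At each vertex $z$ the map $k\mapsto\pi_z(k)$ is a permutation. Averaged over $k$, the expectations of
\[
\sum_\pm|\dv g^{\pi_z(k),\pm}(z)|\qquad\text{and}\qquad\sum_\pm|g_1^{\pi_z(k),\pm}(z)-\hat f_1^\pm(z)|
\]
are therefore exactly $Y$ and $D$. It remains to compare $G^k$ with $g^{\pi_z(k)}$ on the edges at $z$.

On an edge inside a block, Lemma~\ref{lem:cross} bounds $\sum_k|G^k-g^{\pi_z(k)}|$ by $\sum_j\kappa_j$ when $z$ is the initial endpoint. For either endpoint it gives the bound $3\sum_j\kappa_j$. So these edges add at most the right side of \eqref{eq:crossbound} to $\bar D$, and at most six times that amount to $\bar Y$. On an edge between blocks we use $|G^k-g^{\pi_z(k)}|\le2b$. Such edges add at most $4b/R$ to $\bar D$ and $8b/R$ to $\bar Y$.
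\end{proof}

\section{Construction of a corrector}\label{sec:construction}

We keep the setting of Section~\ref{sec:systems} and prove the following.

\begin{thm}\label{thm:exists}
If $\sigma$ is not differentiable at $\theta$, there is a real-valued factor $\varphi$ with $\cE_\theta(\varphi)=\sigma(\theta)$ such that every $f\in\mathfrak F$ with $\E f\in W_\theta$ almost surely calibrates $\theta\cdot x+\varphi$.
\end{thm}

Here is an outline. By Proposition~\ref{prop:slab}, the $m$ values that are sorted at a vertex are nearly independent. So each central order statistic is nearly deterministic, and subtracting a constant reduces the size of $\varphi$ by a factor of about $\sqrt m$. By Proposition~\ref{prop:sort}, the divergence grows by a factor of order $m$. Reducing the size from $M$ to a constant therefore multiplies the divergence by about $M^2$. We can afford this, since it starts at $M^{-(d+1)/2}$.

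Two points require care, because the number of steps is unbounded. First, we keep all ranks rather than only the median, since selecting ranks could multiply $D$ by a constant at each step. Second, rare large values of $\varphi$ need not shrink, so we charge them only logarithmically.

Throughout this section $m$ is a large integer, and
\[
\alpha=\frac1{200},\qquad n=26m,\qquad B=\sqrt m,\qquad\eta=\frac{(\log m)^2}{\sqrt m},\qquad\delta=\frac1{48m},\qquad\tau_0=mK .
\]
Here $r$ and $K$ are chosen from $\delta$ as in \eqref{eq:r} and \eqref{eq:K}. No constant $C$ depends on $m$.

\subsection{Order statistics}

Put $p_k=(m-k+1)/m$, and call the rank $k$ \emph{central} if $\alpha\le p_k\le1-\alpha$.

\begin{lem}\label{lem:order}
Let $X=\varphi(0)$ and $\tau>0$, and let $\Delta$ be as in \eqref{eq:Delta}. Suppose that
\begin{equation}\label{eq:hyp}
\E\min(|X|/\tau,B)\le1,\qquad\E\int_\R\big(\Delta(t)-\Delta(t+\ell)\big)^2\md t\le\frac{C\ell}m\quad\text{for all }\ell\ge\tau .
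\end{equation}
Let $X_1\le\dots\le X_m$ be the order statistics of $m$ copies of $X$ that are conditionally independent given $\cG$. If $m$ is large, then for the central ranks there are numbers $c_k$, depending only on $m$ and the law of $X$, such that $|c_k|\le400\tau$ and
\[
\frac1m\sum_{k\ \mathrm{central}}\E\min\Big(\frac{|X_k-c_k|}{\eta\tau},B\Big)\le\frac C{\log m}.
\]
\end{lem}

\begin{proof}
By Markov's inequality,
\begin{equation}\label{eq:markov}
\P(|X|\ge s\tau)\le1/s\qquad\text{for }0<s\le B .
\end{equation}

We first bound $\Delta$ itself. Fix $T\ge\tau$. Let $t_0$ be uniform on $[-T,T]$, and let $t_j$ be uniform on $[4^jT,2\cdot4^jT]$ for $j\ge1$. Take these to be independent of each other and of everything else. The difference $t_{j+1}-t_j$ lies in $[\tau,9\cdot4^jT]$. Integrating \eqref{eq:hyp} over this range of $\ell$ and dividing by the lengths of the two intervals, we find
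\[
\|\Delta(t_j)-\Delta(t_{j+1})\|_2\le Cm^{-1/2}.
\]
Let $j_*$ be the least $j\ge1$ with $4^jT\ge B\tau$; then $j_*\le C\log m$. Let $t'$ be an independent copy of $-t_{j_*}$. The same computation gives $\|\Delta(t_{j_*})-\Delta(t')\|_2\le Cm^{-1/2}$. By \eqref{eq:markov} we have $\Delta(t_{j_*})\ge-1/B$ and $\Delta(t')\le1/B$, so
\[
|\Delta(t_{j_*})|\le1/B+|\Delta(t_{j_*})-\Delta(t')| .
\]
Adding these estimates yields $\|\Delta(t_0)\|_2\le Cm^{-1/2}\log m$.

Let $S(t)=\P(X>t)$, and let $\hat S(t)$ be the fraction of the $m$ copies that exceed $t$. Given $\cG$, the variable $\hat S(t)$ has mean $S(t)+\Delta(t)$ and variance at most $1/m$. With $\zeta=m^{-1/2}\log m$ we conclude that
\begin{equation}\label{eq:cdf}
\E\int_{-T}^T(\hat S-S)^2\,\md t\le CT\zeta^2\qquad\text{for all }T\ge\tau .
\end{equation}

For central $k$ put $c_k=\sup\{t:S(t)\ge p_k\}$. By \eqref{eq:markov}, $S\le\alpha/2$ on $[400\tau,\infty)$ and $S\ge1-\alpha/2$ on $(-\infty,-400\tau]$. In particular $|c_k|\le400\tau$.

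Note that $X_k>t$ exactly when $\hat S(t)\ge p_k$. So the fraction of ranks that are central and have $t$ strictly between $X_k$ and $c_k$ is at most $|\hat S(t)-S(t)|+1/m$. For $|t|\ge400\tau$ this fraction vanishes unless $|\hat S(t)-S(t)|\ge\alpha/2$. Taking $T=B\eta\tau=\tau(\log m)^2$, we obtain
\[
\frac1m\sum_{k\ \mathrm{central}}\min(|X_k-c_k|,T)\le\int_{|t|\le400\tau}\Big(|\hat S-S|+\frac1m\Big)\md t+\frac4{\alpha^2}\int_{|t|\le T+400\tau}(\hat S-S)^2\,\md t .
\]
By \eqref{eq:cdf} the expectation of the right side is at most $C\tau\zeta+CT\zeta^2\le C\tau\zeta$. Divide by $\eta\tau$.
\end{proof}

\subsection{Iterating the sort}\label{sec:iteration}

Let $\Psi(s)=\int_0^s\min(1,B/t)\,\md t$. This function is increasing and $1$-Lipschitz, and $s\Psi'(s)=\min(s,B)$. We measure the size of a system by
\[
\Lambda(\cS)=\min_{\tau\ge\tau_0}\Big\{\log\tau+\E\Psi\big(|\varphi(0)|/\tau\big)\Big\}\ge0 .
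\]
Let $\tau(\cS)$ be a minimizer. The right derivative in $\log\tau$ is nonnegative there, so
\begin{equation}\label{eq:firstorder}
\E\min\big(|\varphi(0)|/\tau(\cS),B\big)\le1 .
\end{equation}
Call $\cS$ \emph{flat} if $\tau(\cS)\le\tau_0/\eta$.

Put $C_1=\max(C_0,2+16b)$. For an integer $R>r$, call $\cS$ \emph{$R$-good} if
\[
Y(\cS)\le\frac{C_1}{\alpha nR},\qquad D(\cS)\le\frac{2\delta}\alpha,\qquad Z(\cS)\le\frac{C_0}\alpha .
\]

\begin{lem}\label{lem:gain}
Let $m$ be large. Sort a system $\cS$ using blocks of length $R>r$. After a suitable constant is subtracted from $\varphi$ in each $\cS_k$,
\[
\frac1m\sum_{k=1}^m\Lambda(\cS_k)\le\Lambda(\cS)-0.49\log n\cdot\one\{\cS\text{ is $R$-good and not flat}\}.
\]
\end{lem}

\begin{proof}
Write $\tau=\tau(\cS)$ and $X_k=U^k(0)$. Sorting only permutes the values at the origin, so
\begin{equation}\label{eq:unbiased}
\frac1m\sum_k\Big(\log\tau+\E\Psi(|X_k|/\tau)\Big)=\Lambda(\cS).
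\end{equation}
If the indicator vanishes, we subtract nothing and use \eqref{eq:unbiased}.

Suppose that $\cS$ is $R$-good and not flat, and condition on the offset. The copies at the origin are conditionally independent given a set of capacities with abscissas in $(-2R,2R)$. For $\ell\ge\tau\ge mK$ we have
\[
\ell(2RY+D+\delta)+KZ\le C\ell/m .
\]
Proposition~\ref{prop:slab} and \eqref{eq:firstorder} now give the hypotheses of Lemma~\ref{lem:order}. The numbers $c_k$ from that lemma do not depend on the offset. We subtract $c_k$ when $k$ is central, and nothing otherwise.

For central $k$ we test the definition of $\Lambda(\cS_k)$ at $\eta\tau$, which exceeds $\tau_0$. With $z=|X_k-c_k|$,
\[
\Psi\Big(\frac z{\eta\tau}\Big)\le\Psi\Big(\frac z\tau\Big)+\log(1/\eta)\min\Big(\frac z{\eta\tau},B\Big),\qquad\Psi\Big(\frac z\tau\Big)\le\Psi\Big(\frac{|X_k|}\tau\Big)+400 .
\]
For the other ranks we test at $\tau$. Then \eqref{eq:unbiased} and Lemma~\ref{lem:order} give
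\[
\frac1m\sum_k\Lambda(\cS_k)\le\Lambda(\cS)-\Big(1-2\alpha-\frac1m\Big)\log(1/\eta)+C .
\]
As $m\to\infty$, the decrease on the right is $(0.495+o(1))\log n$.
\end{proof}

We now fix $m$ large enough for Lemma~\ref{lem:gain}. This also fixes $\eta$, $\delta$, $r$, $K$ and $\tau_0$.

\begin{prop}\label{prop:flat}
There are flat systems with arbitrarily small $Y$.
\end{prop}

\begin{proof}
Let $N$ be a large integer. Put $R_j=n^{10N-j}$ for $0\le j\le9N$, and $M=\lceil R_0^{2/(d+1)}\rceil$. Generation $0$ consists of the system given by Lemma~\ref{lem:initial}. To form generation $j+1$, sort every member of generation $j$ using blocks of length $R_{j+1}$, and subtract constants as in Lemma~\ref{lem:gain}. Let $Y_j,D_j,Z_j,\Lambda_j$ be the averages over the $m^j$ members of generation $j$. We claim that
\begin{equation}\label{eq:induction}
Y_j\le C_1/R_j,\qquad D_j\le2\delta,\qquad Z_j\le C_0\qquad(0\le j\le9N).
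\end{equation}

This holds for $j=0$, and in fact $D_0\le\delta+C_0/R_0$. Suppose that it holds up to $j$. Subtracting a constant does not change $Y$, $D$ or $Z$. We have $(1+12m)/n\le1/2$ and $48m\delta=1$, so Proposition~\ref{prop:sort} gives $Z_{j+1}\le C_0$ and
\[
Y_{j+1}\le\frac{C_1/2+1+8b}{R_{j+1}}\le\frac{C_1}{R_{j+1}},\qquad D_{j+1}\le D_j+\frac{C_1+1+4b}{R_{j+1}}.
\]
Summing these increments gives $D_{j+1}\le\delta+Cn^{-N}$, which is at most $2\delta$ for large $N$. This proves \eqref{eq:induction}.

By Markov's inequality, a fraction at least $1-3\alpha$ of generation $j$ is $R_{j+1}$-good. Suppose that in every generation $j<9N$ the fraction of flat systems is at most $\alpha$. Then Lemma~\ref{lem:gain} gives
\[
0\le\Lambda_{9N}\le\Lambda_0-9N(1-4\alpha)(0.49)\log n\le\Lambda_0-4.3\,N\log n .
\]
On the other hand, since $d\ge4$, for large $N$ we have
\[
\Lambda_0\le\log M+C\le\frac2{d+1}\,10N\log n+C\le4N\log n+C .
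\]
This is a contradiction for large $N$.

So in some generation $j$ the fraction of flat systems exceeds $\alpha$. By Markov's inequality, one of them has $Y\le C_1/(\alpha R_j)\le Cn^{-N}$.
\end{proof}

\subsection{Passing to the limit}\label{sec:limit}

Calibration depends only on the order of the values of $u$. Indeed, if $|g|\le J$, then $g$ calibrates $u$ exactly when, on every edge,
\begin{equation}\label{eq:order}
g_i(x)<J_i(x)\ \Rightarrow\ u(x+\ev_i)\le u(x),\qquad g_i(x)>-J_i(x)\ \Rightarrow\ u(x+\ev_i)\ge u(x).
\end{equation}
These conditions make sense for $u$ with values in $[-\infty,\infty]$, and they define a closed set.

\begin{proof}[Proof of Theorem~\ref{thm:exists}]
Take flat systems with $Y\to0$. By \eqref{eq:firstorder}, each satisfies
\[
\P(|\varphi(0)|\le2\tau_0/\eta)\ge1/2 .
\]
Regard $\varphi$ as taking values in $[-\infty,\infty]$, and let $(J,\varphi,g)$ be a subsequential weak limit of $(J,\varphi,g^+)$. The limit is stationary and satisfies $|g|\le J$, $\dv g=0$ and \eqref{eq:order}. Also, $\varphi(0)$ is finite with probability at least $1/2$.

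Let $\chi=\one\{\varphi=+\infty\}$. By \eqref{eq:order},
\[
\E\sum_iJ_i|\nabla_i\chi|=\E\sum_ig_i\nabla_i\chi=0 .
\]
So $\chi$ is almost surely constant on $\Z^d$, and the same is true of $\one\{\varphi=-\infty\}$. Hence, with probability at least $1/2$, $\varphi$ is finite everywhere. Condition on this invariant event. The conditional law of $J$ is invariant and absolutely continuous with respect to the original law, so by ergodicity it is unchanged. Lemma~\ref{lem:exact} shows that $f^+$ calibrates $\theta\cdot x+\varphi$.

Finally, replace $\varphi(x)$ by its conditional median
\[
\inf\{t:\P(\varphi(x)\le t\mid J)\ge1/2\}.
\]
This is a real-valued factor. Medians preserve almost sure inequalities and commute with adding constants. Since $f^+$ is a function of $J$, condition \eqref{eq:order} for $f^+$ continues to hold. A second application of Lemma~\ref{lem:exact} completes the proof.
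\end{proof}

\section{Flux through the level sets}\label{sec:rational}

Let $\varphi$ be a real-valued factor and $u=\theta\cdot x+\varphi$. Suppose that $f^+,f^-\in\mathfrak F$ both calibrate $u$, and put $v=f^+-f^-$. Then $v$ vanishes on every edge where $\nabla u\ne0$. Consequently, for any set $\mathcal T\subseteq\R$, the flow
\[
v_i^{\mathcal T}(x)=v_i(x)\one\{u(x)\in\mathcal T\}
\]
has zero divergence. Let
\[
\mathcal C=\{t\in\R:\P(u(x)=t)>0\text{ for some }x\}.
\]
This set is countable and is invariant under adding elements of $\theta\cdot\Z^d$. We treat $\mathcal C$ and its complement separately.

\begin{lem}\label{lem:atoms}
$\E v^{\mathcal C}(0)\in\spn\cL_\theta$.
\end{lem}

\begin{proof}
It is enough to treat one coset $\mathcal T=t+\theta\cdot\Z^d$. The deterministic flow $\bar v=\E v^{\{t\}}$ has zero divergence and is $\cL_\theta$-periodic. We have $\P(u(x)=t)=\P(u(0)=t-\theta\cdot x)$. Therefore $\bar v$ is summable over $\Z^d/\cL_\theta$, and
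\[
\sum_{x\in\Z^d/\cL_\theta}\bar v(x)=\E v^{\mathcal T}(0).
\]
Let $\xi\perp\cL_\theta$, and let $\chi^N(x)$ be $\xi\cdot x$ truncated at $\pm N$. This is a bounded function on $\Z^d/\cL_\theta$. Summation by parts on the quotient gives $\sum_{x,i}\bar v_i(x)\nabla_i\chi^N(x)=0$. Letting $N\to\infty$, dominated convergence yields $\xi\cdot\E v^{\mathcal T}(0)=0$.
\end{proof}

\begin{lem}\label{lem:diffuse}
$\E v^{\R\setminus\mathcal C}(0)=0$.
\end{lem}

\begin{proof}
We treat the first coordinate; the others are handled in the same way.

Obtain $J'$ from $J$ by resampling the capacities with nonnegative abscissa. Independently, obtain $J''$ from $J$ by resampling those with negative abscissa. Then $J'$ and $J''$ are independent. We use primes for the factors computed from them.

Let $\mathcal U'$ and $\mathcal U''$ be the countable ranges of $u'$ and $u''$. By independence, $\mathcal U'\cap\mathcal U''\subseteq\mathcal C$ almost surely. Thus $\R\setminus\mathcal C$ is the disjoint union of
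\[
\mathcal T'=\R\setminus(\mathcal C\cup\mathcal U')\qquad\text{and}\qquad\mathcal T''=\mathcal U'\setminus\mathcal C ,
\]
where $\mathcal T'$ misses $\mathcal U'$ and $\mathcal T''$ misses $\mathcal U''$.

The flow $h=v^{\mathcal T'}$ is transversely stationary, because a transverse translation changes all values of $u$ and $u'$ by the same element of $\theta\cdot\Z^d$. By \eqref{eq:parts} with $\chi=1$, the flux $\E h_1[y]$ does not depend on $y$. We show that it is zero.

A factor can be approximated in probability by functions of finitely many capacities. So, as $y\to-\infty$, the variable $\psi[y]:=u[y]-u'[y]$ tends to $0$ in probability, and
\[
\beta(y):=\sum_\pm\E\big|f_1^\pm[y]-(f_1^\pm)'[y]\big|\to0 .
\]
Fix $s>0$ and $p<q<0$, and put $\chi=\one\{\psi>s\}-\one\{\psi<-s\}$. By \eqref{eq:tangent} and \eqref{eq:parts},
\[
\langle|v\nabla\chi|\rangle_{p,q}\le\beta(q)+\beta(p-1).
\]
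Now apply \eqref{eq:parts} to $h$ and $|\chi|$. Since $|h|\le|v|\le2b$,
\[
\big|\E\big(h_1[q]\one\{|\psi[q]|>s\}\big)\big|\le\beta(q)+\beta(p-1)+2b\,\P(|\psi[p]|>s).
\]
Let $p\to-\infty$ and then $s\downarrow0$. If $h_1[q]\ne0$, then $u[q]\notin\mathcal U'$, so $\psi[q]\ne0$. We obtain $|\E h_1[q]|\le\beta(q)$. Letting $q\to-\infty$ shows that the flux is zero.

The same argument with $J''$, on slabs $0<p<q$, shows that $v^{\mathcal T''}$ has zero flux. There we let $q\to\infty$ first, and use that $v_1^{\mathcal T''}[p-1]\ne0$ forces $u[p]=u[p-1]\notin\mathcal U''$. Adding the two fluxes proves the lemma.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:rational}}

Let $w\ne w'$ belong to $W_\theta$. Then $\sigma$ is not differentiable at $\theta$. By Proposition~\ref{prop:duality} there are $f^+,f^-\in\mathfrak F$ with means $w$ and $w'$. By Theorem~\ref{thm:exists} there is a factor $\varphi$ such that both calibrate $\theta\cdot x+\varphi$. Lemmas~\ref{lem:atoms} and~\ref{lem:diffuse} give
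\[
w-w'=\E v^{\mathcal C}(0)+\E v^{\R\setminus\mathcal C}(0)\in\spn\cL_\theta .
\]

\subsection{Proof of Theorem~\ref{thm:corrector}}

Take $\varphi$ from Theorem~\ref{thm:exists}; this gives item~1. The probability in item~3 is at most $\P(|\varphi(0)|\ge h)$, which tends to zero. In particular $u$ is almost surely unbounded above and below, so every $A_t$ is non-constant.

Let $f\in\mathfrak F$ calibrate $u$. Then $f$ also calibrates $\one_{A_t}$ for every $t$. If $A$ differs from $A_t$ at finitely many vertices, then, summing over edges,
\[
\sum\big(J|\nabla\one_A|-J|\nabla\one_{A_t}|\big)\ge\sum f\,\nabla(\one_A-\one_{A_t})=0,
\]
because $\dv f=0$. So $A_t$ is a ground state.

\appendix

\section{Proof of Lemma~\ref{lem:classes}}\label{sec:appendix}

Let $A$ minimize $\Per_N$. Comparison with the half-space shows that $A$ has at most $Cs_N$ boundary edges in $E_N$.

We begin with the usual density estimate. Let $x$ be an endpoint of a boundary edge, and write $Q(s)=x+Q_s$. Suppose that $Q(M+1)\subseteq Q_N$. Put $V(s)=|A\cap Q(s)|$, so that $V(1)\ge1$. For $1\le s\le M$, at most $V(s+1)-V(s)$ edges join $A\cap Q(s)$ to $A\setminus Q(s)$. Removing $Q(s)$ from $A$ cannot lower $\Per_N$. Hence the whole edge boundary of $A\cap Q(s)$ has at most $(1+b)(V(s+1)-V(s))$ edges. The isoperimetric inequality gives
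\[
V(s+1)-V(s)\ge cV(s)^{(d-1)/d},
\]
and so $V(M)\ge cM^d$. The same holds for the complement of $A$. By the relative isoperimetric inequality in a cube \cite{BL}, $Q(M)$ contains at least $cM^{d-1}$ boundary edges of $A$.

Partition $\Z^d$ into cubic \emph{cells} of side $M$. A cell is \emph{inner} if its $\ell^\infty$ distance from $\Z^d\setminus Q_N$ exceeds $M+1$. The other cells that meet $Q_N$ are \emph{outer}. An inner cell is \emph{mixed} if it contains an endpoint of a boundary edge of $A$. Put $n_0=s_NM^{1-d}$. For large $N$ there are at most $Cn_0$ outer cells. By the density estimate there are at most $Cn_0$ mixed cells.

View the cells as the vertices of a copy of $\Z^d$, and call two of them $*$-adjacent if their $\ell^\infty$ distance is one. We claim that every $*$-component of mixed cells is $*$-adjacent to an outer cell. Suppose that one is not. Then all its $*$-neighbors are inner and not mixed. The exterior $*$-boundary of a finite $*$-connected subset of $\Z^d$ is connected in the nearest-neighbor sense \cite{Timar}, so $\one_A$ is constant on this boundary. Give the same value to the component and to all cells that it encloses. This strictly lowers $\Per_N$, which is impossible.

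So the set of mixed cells has at most $Cn_0$ elements, and each of its $*$-components touches a fixed set of at most $Cn_0$ cells. An exploration started from the outer cells determines it after at most $Cn_0$ binary queries. Hence there are at most $e^{Cn_0}$ possibilities for this set.

The remaining inner cells form at most $Cn_0$ nearest-neighbor components, since each component is adjacent to a mixed or outer cell. On each component $\one_A$ is constant. Thus there are at most $e^{Cn_0}$ possibilities for the set of mixed cells together with the values of $\one_A$ on the other inner cells.

For each possibility that occurs for some $J$, let $\Gamma$ consist of the members of $\cA_N$ that take these values on the other inner cells and have at most $Cs_N$ boundary edges in $E_N$. Items 1 and 2 hold by construction. Members of $\Gamma$ can differ only on mixed and outer cells. These contain at most $Cn_0M^d=CMs_N$ vertices, which gives item~3. \qed

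\end{document}
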